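\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Global well-posedness and scattering for the energy-supercritical, defocusing Hartree equation for radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing Hartree equation with potential $|x|^{-\gamma}$ for radial data of arbitrary size in the critical space $\dot H^{\gamma/2-1}(\R^n)$. We prove global well-posedness and scattering for an interval of energy-supercritical exponents $\gamma>4$ in every dimension $n\ge7$, and for all $3\le\gamma\le\sqrt n/5$. No a priori bound is assumed, and the spacetime bounds are polynomial in the size of the data. For $\gamma=4$ and $n\ge6$ we obtain a scale-invariant spacetime bound which is linear in the energy, and we show that this dependence is optimal. The proofs rest on a monotonicity formula at the critical regularity which measures the incoming part of the solution.
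\end{abstract}

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
iu_t+\Delta u&=f(u)\quad\text{in }\R\times\R^n,\\
u(0)&=\varphi,
\end{aligned}\right.
\end{equation}
where $f(u)=(V*|u|^2)u$ and $V(x)=|x|^{-\gamma}$, $2<\gamma<n$. Solutions are understood in the sense of Duhamel's formula
\[
u(t)=e^{it\Delta}\varphi-i\int_0^te^{i(t-\tau)\Delta}f(u(\tau))\,d\tau .
\]
Regular solutions conserve the mass $\|u\|_2^2$ and the energy
\[
E(u)=\frac12\|\nabla u\|_2^2+\frac14\int (V*|u|^2)|u|^2\,dx .
\]
The scaling $u\mapsto\lambda^{(n+2-\gamma)/2}u(\lambda^2t,\lambda x)$ preserves the equation and the $\dot H^s$ norm, where throughout
\[
s=\frac\gamma2-1 .
\]
Thus $\gamma=4$ is energy-critical. For $\gamma>4$ both conserved quantities lie below the scaling.

In the energy-subcritical case, scattering in the energy space goes back to Ginibre and Velo \cite{GV} and Nakanishi \cite{Na}. The mass-critical exponent $\gamma=2$ was recently settled in \cite{MMRZ}. For $\gamma=4$ and $n\ge5$, Miao, Xu and Zhao \cite{MXZ1} proved that radial $\dot H^1$ data give global solutions which scatter, with
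\begin{equation}\label{old}
\|u\|_{L^6_tL_x^{6n/(3n-8)}}\le C(E).
\end{equation}
Their argument follows Bourgain \cite{Bo} and Tao \cite{Tao}, and its bound is exponential in a power of the energy. They removed the radial assumption in \cite{MXZ2} by induction on energy. See also Li, Miao and Zhang \cite{LMZ} for a concentration-compactness approach.

For $\gamma>4$ there is a local and small data theory (see \cite{AR}), but we know of no earlier global result for arbitrary large data, radial or not. For the energy-supercritical Schr\"odinger equation with a power nonlinearity, scattering is known under an a priori bound on the critical norm \cite{KV,Mu} and for special classes of large data \cite{BDSW}. In that setting defocusing solutions can blow up \cite{MRRS,BCGS}.

We show that the Hartree equation behaves differently, for the following heuristic reason. When $\gamma\le n-2$ and $u$ is radial, the potential $V*|u|^2$ is a decreasing function of $|x|$. A classical particle in such a potential never gains inward speed, however the potential depends on time. This observation is familiar from symmetric plasmas \cite{Ho}. Our new ingredient is a quantum version of it at the critical regularity. Let $D$ be the generator of dilations and $\nu=(n-2)/2$. We prove that
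\[
\Big(F_s(D)\,|x|^{-s}u,\ |x|^{-s}u\Big),\qquad F_s(p)=\Big(p^2+\nu^2-p\sqrt{p^2+\nu^2}\Big)^s,
\]
decreases in time, after the addition of a nonnegative quartic term when $\gamma$ is near $4$. This quantity behaves like $\|u\|_{\dot H^s}^2$ on incoming waves and like $\||x|^{-s}u\|_2^2$ on outgoing waves. Its dissipation controls the scale-invariant norm $\|V*|u|^2\|_{L^1_tL^\infty_x}$.

Monotone functions of $D$ were used as multipliers by Soffer \cite{So1}, who treated $\tanh(D/R)$ and analytic repulsive potentials at the $L^2$ level. In \cite{So2} he used weighted versions for smooth localized time-dependent potentials. The sign of the commutator of a bounded function of $D$ with a function of $|x|$ is the subject of the Howland--Kato problem \cite{Ka,FI}. Here the potential is arbitrarily large and need not be analytic, and the multiplier has to carry exactly the critical scaling.

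Set $\|u\|_Y=\|V*|u|^2\|_{L^\infty_x}^{1/2}$, and let $\dot S^s$ be the Strichartz norm recalled in Section 2. Our main result is the following.

\begin{theorem}\label{main}
For each $n\ge7$ there is $\varepsilon_n\in(0,1/8]$ with the following property. Assume one of
\[
\text{\rm(I)}\ \ n\ge6,\ \gamma=4;\qquad
\text{\rm(II)}\ \ n\ge7,\ 4<\gamma\le4+\varepsilon_n;\qquad
\text{\rm(III)}\ \ 3\le\gamma\le\tfrac15\sqrt n .
\]
Let $\varphi\in\dot H^s(\R^n)$ be radial and $A=\|\varphi\|_{\dot H^s}$. Then \eqref{eq} has a unique global solution $u\in C^0_t\dot H^s_x\cap L^2_{t,\rm loc}Y$, and
\begin{align}
\int_\R\big\|V*|u(t)|^2\big\|_{L^\infty_x}\,dt&\le C(A^2+A^4),\label{b1}\\
\|u\|_{\dot S^s(\R)}&\le CA(1+A)^{2\gamma+1},\label{b2}
\end{align}
with $C=C(n,\gamma)$. In case {\rm(III)} the term $A^4$ can be omitted from \eqref{b1}.
\end{theorem}

In particular, every $\gamma>4$ is covered once $n\ge25\gamma^2$. At the energy-critical exponent, \eqref{old} takes the same form as the Strichartz estimate for the free equation.

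\begin{theorem}\label{crit}
Let $n\ge6$ and $\gamma=4$, and let $u$ be a radial solution of energy $E$. Then
\begin{gather}
\int_\R\big\|V*|u|^2\big\|_{L^\infty_x}dt+\int_\R\int_{\R^n}\Big(\frac{|\nabla u|^2}{|x|^2}+\frac{|u|^2}{|x|^4}\Big)dx\,dt\le C_nE,\label{b3}\\
\|u\|_{L^6_tL_x^{6n/(3n-8)}(\R\times\R^n)}\le C_nE^{1/2}.\label{b4}
\end{gather}
The bound \eqref{b3} is optimal: for every $E>0$ there is a radial solution of energy $E$ with $\int_\R\|V*|u|^2\|_{L^\infty_x}dt\ge c_nE$.
\end{theorem}

Scattering and persistence of regularity follow from these global bounds.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main} there are $\varphi_\pm\in\dot H^s$ such that
\[
\|u(t)-e^{it\Delta}\varphi_\pm\|_{\dot H^s}\to0\quad\text{as }t\to\pm\infty .
\]
The map $\varphi\mapsto u\in\dot S^s(\R)$ is Lipschitz on bounded sets of radial data. If $\varphi\in H^\sigma$ with $\sigma\ge s$, then $\sup_t\|u(t)\|_{H^\sigma}\le C(A,\sigma)\|\varphi\|_{H^\sigma}$.
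\end{corollary}

\begin{remark}
We do not reach the whole range $4\le\gamma<n$. Nothing is proved here for nonradial data, or for $\gamma>n-2$, which includes $n=5$. The constant $1/5$ is not optimized, but Remark \ref{barrier} shows that the order $\sqrt n$ cannot be improved with multipliers of our type. We do not claim that the exponents in \eqref{b2} and \eqref{b4} are sharp for large data.
\end{remark}

Section 2 contains the notation and the basic estimates. The monotonicity formula and the resulting Morawetz inequality are proved in Section 3. Sections 4 and 5 give the local theory and a perturbation lemma, and the theorems are proved in Section 6.

\section{Notations and basic estimates}

We always assume (I), (II) or (III), with $\varepsilon_n\le1/8$ to be fixed in Section 3.4. In particular $s\ge1/2$ and $\gamma\le n-2$. Constants in $\lesssim$ and $\sim$ may depend on $n$ and $\gamma$. We write $\jb p=(1+|p|^2)^{1/2}$, and $P_N$, $P_{\le N}$ denote the usual Littlewood--Paley projections. Let
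\[
\|u\|_{\dot S^s(I)}=\sup\Big\{\big\||\nabla|^su\big\|_{L^q_tL^r_x(I\times\R^n)}:\ \tfrac2q+\tfrac nr=\tfrac n2,\ 2\le q\le\infty\Big\}.
\]
Note that $\|u\|_Y=\sup_{x_0}\||x-x_0|^{-\gamma/2}u\|_2$ is a translation-invariant norm.

\begin{lemma}\label{str}
If $iu_t+\Delta u=G$ on an interval $I\ni t_0$, then
\[
\|u\|_{\dot S^s(I)}+\|u\|_{L^2_t(I;Y)}\lesssim\|u(t_0)\|_{\dot H^s}+\|G\|_{L^1_t(I;\dot H^s)} .
\]
\end{lemma}

\begin{proof}
The $\dot S^s$ bound is the Strichartz estimate \cite{KT}. Applying its endpoint case to each $P_Nu$ and summing the squares, we also control $u$ in $L^2_t\dot B^s_{2n/(n-2),2}$. This Besov space embeds in the Lorentz space $L^{2n/(n-\gamma),2}$ by \cite{Pe}. The latter embeds in $Y$ by H\"older's inequality, since $V\in L^{n/\gamma,\infty}$.
\end{proof}

\begin{lemma}\label{tri}
Let $T(u_1,u_2,u_3)=(V*(u_1\bar u_2))u_3$. For $\sigma\ge0$,
\[
\|T(u_1,u_2,u_3)\|_{\dot H^\sigma}\lesssim_\sigma\sum_{j=1}^3\|u_j\|_{\dot H^\sigma}\prod_{l\ne j}\|u_l\|_Y .
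\]
\end{lemma}

\begin{proof}
We have $|V*(u_1\bar u_2)|^2\le(V*|u_1|^2)(V*|u_2|^2)$ and $\int(V*|u_j|^2)|u_3|^2=\int|u_j|^2(V*|u_3|^2)$. Hence $\|T\|_2\le\|u_j\|_2\prod_{l\ne j}\|u_l\|_Y$ for each $j$. The operators $P_{\le N}$ are uniformly bounded on $Y$, and $P_NT$ vanishes when every $u_j$ is replaced by $P_{\le N/16}u_j$. Therefore
\[
\|P_NT\|_2\lesssim\sum_j\|P_{>N/16}u_j\|_2\prod_{l\ne j}\|u_l\|_Y .
\]
For $\sigma>0$, multiply by $N^\sigma$ and take the $\ell^2$ norm in $N$.
\end{proof}

Radial functions will be regarded as functions of $y=\log|x|\in\R$. On this line we use
\[
\hat z(p)=\int z e^{-ipy}dy,\qquad D=-i\partial_y,\qquad (z_1,z_2)=\int z_1\bar z_2\,dy,\qquad \|z\|_{H^\alpha}=\|\jb D^\alpha z\|_2 .
\]
To a radial function $u$ we associate
\[
w=|S^{n-1}|^{1/2}|x|^{\nu-s}u,\qquad z=e^yw,\qquad\Phi=V*|u|^2,\qquad h_\Phi=-\partial_y\Phi ,
\]
where $\nu=(n-2)/2$. Then $\|z\|_2=\||x|^{-s}u\|_2$ and $\|w\|_2=\||x|^{-\gamma/2}u\|_2$. If $u$ is a Schwartz function, so are $w$ and $z$. The Mellin transform diagonalizes the $\dot H^s$ norm (see \cite{Ya}):
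\begin{equation}\label{mellin}
\|u\|_{\dot H^s}^2=(m(D)z,z),\qquad m(p)=4^s\left|\frac{\Gamma(\frac n4+\frac{s+ip}2)}{\Gamma(\frac n4-\frac{s-ip}2)}\right|^2 .
\end{equation}
By Stirling's formula, $m\sim\jb p^{2s}$ and $|m'|\lesssim\jb p^{2s-1}$. For $s=1$ we have $m=p^2+\nu^2$.

\begin{lemma}\label{ker}
Let $g(y)$ be the mean of $|x-e_1|^{-\gamma}$ over the sphere $|x|=e^y$. Put $h=-g'$ and $\kappa=(n-\gamma)/2\ge1$. Then $g(y)=e^{-\gamma y}g(-y)$, and $h$ is a probability density whose Laplace transform is
\begin{equation}\label{lap}
\cH(\zeta):=\int he^{\zeta y}dy=c_{n,\gamma}\,\frac{\Gamma(1+\frac\zeta2)}{\Gamma(\kappa+\frac\zeta2)}\cdot\frac{\Gamma(\frac{\gamma-\zeta}2)}{\Gamma(\kappa+\frac{\gamma-\zeta}2)},\qquad-2<\re\zeta<\gamma .
\end{equation}
We have $|\hat h(\xi)|\lesssim\jb\xi^{-(n-\gamma-1)}$, and $h>0$ everywhere if $\kappa>1$. For radial $u$,
\[
\Phi=g*|w|^2,\qquad h_\Phi=h*|w|^2\ge0,\qquad\|u\|_Y=\|w\|_2 .
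\]
\end{lemma}

\begin{proof}
The symmetry of $g$ and the formula for $\Phi$ follow from homogeneity. For $0<\re\zeta<\gamma$, the composition formula for Riesz potentials \cite[Chapter V]{St} gives
\[
\int ge^{\zeta y}dy=\frac1{|S^{n-1}|}\int_{\R^n}|x|^{\zeta-n}|x-e_1|^{-\gamma}dx=c\,\frac{\Gamma(\frac\zeta2)\Gamma(\frac{\gamma-\zeta}2)}{\Gamma(\frac{n-\zeta}2)\Gamma(\frac{n-\gamma+\zeta}2)},\qquad c>0 .
\]
Multiplication by $\zeta$ yields \eqref{lap}. For $\alpha,\beta>0$,
\begin{equation}\label{beta}
\frac{\Gamma(\alpha+\frac\zeta2)}{\Gamma(\alpha+\beta+\frac\zeta2)}=\frac2{\Gamma(\beta)}\int_{-\infty}^0e^{\zeta y}e^{2\alpha y}(1-e^{2y})^{\beta-1}dy .
\end{equation}
So $h$ is the convolution of a positive density on $y<0$ (a point mass at $0$ if $\kappa=1$) with a positive density on $y>0$. The remaining claims follow from $g(-\infty)=1$ and Stirling's formula.
\end{proof}

For $a\in L^1(\R)$, a polynomially bounded symbol $\Theta$ and a Schwartz function $z$, define
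\[
B(a,\Theta)[z]=\frac1{4\pi^2}\iint\hat a(p-q)\,\Theta(p,q)\,\hat z(q)\overline{\hat z(p)}\,dp\,dq .
\]
Thus $B(a,\beta(p)\beta(q))[z]=\int a|\beta(D)z|^2$ for real $\beta$, and $B(a,p+q)[z]=2\int a\im(\bar zz_y)$. If $|\Theta|\le\jb p^\alpha\jb q^\alpha\vartheta(p-q)$, Young's inequality gives
\begin{equation}\label{schur}
|B(a,\Theta)[z]|\le\frac1{2\pi}\|\hat a\vartheta\|_{L^1}\|z\|_{H^\alpha}^2 .
\end{equation}
We also need a localized form of this estimate.

\begin{lemma}\label{loc}
Let $b>0$ and $e^{2b|y|}a\in L^1$. Let $\Theta$ be holomorphic near $\{|\im p|,|\im q|\le b\}$ and satisfy there
\[
|\Theta(p,q)|\le\jb{\re p}^\alpha\jb{\re q}^\alpha\vartheta(\re(p-q)),
\]
with $\vartheta$ of polynomial growth. Put $W_{y_0}=z/(2\cosh b(y-y_0))$. Then
\[
|B(a(\cdot-y_0),\Theta)[z]|\le\frac2\pi\sup_{|\eta|\le2b}\|\hat a(\cdot+i\eta)\vartheta\|_{L^1}\,\|W_{y_0}\|_{H^\alpha}^2 .
\]
\end{lemma}

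\begin{proof}
By translation we may take $y_0=0$. Then $\hat z(q)=\hat W_0(q+ib)+\hat W_0(q-ib)$, and $\hat W_0$ is holomorphic in $|\im q|<b$ and rapidly decreasing in the closed strip. This splits $B$ into four terms. In each of them, shift the contours in $p$ and $q$ by $\pm ib$ so that $\hat W_0$ is evaluated on the real line, and apply the argument for \eqref{schur}.
\end{proof}

\section{Monotonicity formula and Morawetz inequality}

In this section $u$ is a radial solution of \eqref{eq} which is $C^1$ in time with values in the Schwartz class.

\subsection{A commutator identity}

Since $|x|^2\Delta=(\partial_y+\nu)^2-\nu^2$ on radial functions, the equation reads
\[
iz_t=e^{-y}Q(D)w+\Phi z,\qquad Q(p)=(p-is)^2+\nu^2 .
\]
For a real symbol $F$ put $\cP_F=-2\im(\Phi z,F(D)z)$. The relation $\hat h_\Phi(\xi)=-i\xi\hat\Phi(\xi)$ shows that
\begin{equation}\label{PF}
\cP_F=B(h_\Phi,\Theta_F)[z],\qquad\Theta_F(p,q)=-\frac{F(p)-F(q)}{p-q}.
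\end{equation}

\begin{lemma}\label{ident}
Let $F$ be real on $\R$, and holomorphic and polynomially bounded near $|\im p|\le1$. Then
\[
\frac d{dt}(F(D)z,z)=-\frac1{2\pi}\int\cK_F(p)|\hat w(p)|^2dp-\cP_F,\qquad\cK_F(p)=-2\im\big[Q(p)F(p+i)\big].
\]
\end{lemma}

\begin{proof}
The derivative equals $2\im(e^{-y}Q(D)w+\Phi z,F(D)z)$. Now use $e^{-y}F(D)e^yw=F(D-i)w$ and $\overline{F(p-i)}=F(p+i)$ for real $p$.
\end{proof}

Let $\omega(p)=\sqrt{p^2+\nu^2}$. In the strip $|\im p|<\nu$ both $\omega$ and $\omega-p$ are holomorphic and nowhere zero. So we may define, with the branches that are positive on $\R$,
\[
F_\sigma=\big(\omega(\omega-p)\big)^\sigma,\qquad G_\sigma=-F_\sigma'=\sigma\,\omega^{\sigma-2}(\omega-p)^{\sigma+1}.
\]
On $\R$ we have $F_1\ge\nu^2/2\ge1$. In every closed substrip, $|F_1(p)|\sim1$ for $\re p\ge0$ and $|F_1(p)|\sim\jb p^2$ for $\re p\le0$.

\subsection{The kinetic term}

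\begin{lemma}\label{kin}
We have $\cK_{F_s}(p)\gtrsim1$ for all $p\in\R$.
\end{lemma}

\begin{proof}
In each of the cases (I)--(III),
\[
\max(s,1)\le\nu/2,\qquad|s^2-1|\le\nu^2/48 .
\]
Below $\omega=\omega(p)$ with $p$ real. Put $\phi(\zeta)=\log(\zeta^2+\nu^2)$ and $a(t)=\im\phi(p+it)$. The argument of $Q(p)F_s(p+i)$ is
\[
\Psi=-s\mu+s\,a(1)-a(s),\qquad\text{where}\quad\mu=-\arg\Big(1-\frac{p+i}{\omega(p+i)}\Big).
\]
The function $a$ is odd, and $|a'''(t)|\le4(p^2+\nu^2/4)^{-3/2}\le32\omega^{-3}$ for $|t|\le\nu/2$. Hence $|(a(t)/t)'|\le\frac{32}3t\omega^{-3}$ for $0<t\le\nu/2$, and
\begin{equation}\label{k1}
|s\,a(1)-a(s)|\le\frac{16}3s|s^2-1|\omega^{-3}\le\frac{s\nu^2}{9\omega^3}.
\end{equation}

Next write $p+i=\nu\sinh\tau$ with $\tau=\tau_1+i\tau_2$ and $|\tau_2|<\pi/2$. Then $\mu=\arg(1+e^{2\tau})$ and
\[
\nu\cosh\tau_1\sin\tau_2=1,\qquad0<\tau_2\le\frac\pi{3\nu}\le\frac\pi6,\qquad\nu^2\cosh^2\tau_1\le\omega^2+1\le\frac54\omega^2 .
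\]
It follows that $0<\mu\le2\tau_2$, so that $s\mu\le\pi/3$, and that
\[
\mu\ge\sin\mu\ge\frac{\sin2\tau_2}{1+e^{-2\tau_1}}\ge\frac{\sqrt3}{\nu(1+e^{-2\tau_1})\cosh\tau_1}.
\]
Since $1+e^{-2\tau_1}\le4\cosh^2\tau_1$, we get $\mu\ge\nu^2/(4\omega^3)$. If $p\ge0$, then $\tau_1\ge0$ and $\mu\ge1/(2\omega)$.

Together with \eqref{k1} this gives $-\pi/2\le\Psi\le-s\mu/2$. Therefore $\cK_{F_s}\gtrsim\jb p^2|F_s(p+i)|\mu$. The right side is $\gtrsim\jb p$ for $p\ge0$ and $\gtrsim\jb p^{2s-1}$ for $p\le0$.
\end{proof}

\subsection{The potential term in high dimensions}

\begin{proposition}\label{high}
In case {\rm(III)} we have $\cP_{F_s}\ge0$.
\end{proposition}

\begin{proof}
\emph{Step 1: factorization of $h_\Phi$.} Let $k=\lfloor3\gamma\rfloor$ and $\lambda=\gamma\sqrt{8k}$. Then $k\ge\max(2\gamma,8)$, $\lambda\ge\gamma+2k$ and $\kappa>k+2$. By \eqref{lap} and \eqref{beta}, $\cH$ is the product of
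\[
\prod_{j=0}^k\frac1{(2+2j+\zeta)(\gamma+2j-\zeta)}
\]
and the Laplace transform of a finite positive measure. For $0<\alpha\le\alpha'$, the quotient $(\alpha'\pm\zeta)/(\alpha\pm\zeta)$ is also such a transform. We may therefore replace the factor with $j=0$ by $(\gamma^2-\zeta^2)^{-1}$, and each of the others by $(1-\zeta^2/\lambda^2)^{-1}$. This shows that
\[
h_\Phi=a*H,\qquad\hat a(\xi)=(1+\xi^2/\lambda^2)^{-k},
\]
where $H$ is the convolution of $e^{-\gamma|y|}$ with a finite positive measure. In particular $H(y)\le e^{\gamma|y-y'|}H(y')$. The function $a$ is an even probability density with variance $2k/\lambda^2=(2\gamma)^{-2}$. Jensen's inequality gives
\begin{equation}\label{h1}
h_\Phi\ge H\int a(y)e^{-\gamma|y|}dy\ge e^{-1/2}H .
\end{equation}

\emph{Step 2: the symbol.} Let $R=(\nu^2-\gamma^2)^{1/2}$. Since $n\ge25\gamma^2$, we have $R\ge\nu-1\ge12\gamma^2$. In the strip $|\im p|\le\gamma$ we have $|\omega|^2\ge(\re p)^2+R^2\ge|p|^2$. The function $\ell=\log G_s$ satisfies $\ell'=(s-2)p/\omega^2-(s+1)/\omega$, so in this strip
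\[
|\ell'|\le\frac\gamma{\sqrt{(\re p)^2+R^2}},\qquad|\ell''|\le\frac{2\gamma}{R^2}.
\]
For $p,q$ in the strip put
\[
\Lambda(p,q)=\frac{\Theta_{F_s}(p,q)}{\sqrt{G_s(p)}\sqrt{G_s(q)}}=\int_0^1e^{\epsilon(t)}dt,\qquad\epsilon(t)=\ell(q+t(p-q))-\frac{\ell(p)+\ell(q)}2 .
\]
Let $\Omega$ be half the integral of $|\ell'|$ along the segment $[q,p]$. Then $|\epsilon(t)|\le\Omega\le\gamma|p-q|/(2R)$. The error bound for the trapezoidal rule gives $|\int_0^1\epsilon\,dt|\le\gamma|p-q|^2/(6R^2)$. Write $\re(p-q)=\gamma v$, so that $|p-q|^2\le\gamma^2(v^2+4)$. Then
\[
|\Lambda-1|\le\frac{|p-q|^2}{R^2}\Big(\frac\gamma6+\frac{\gamma^2}8e^\Omega\Big)\le\frac{\gamma^2|p-q|^2}{5R^2}e^\Omega\le\frac{v^2+4}{720}e^\Omega .
\]
Moreover
\[
\Omega\le\gamma\operatorname{arsinh}\frac{\gamma|v|}{2R}+\frac{\gamma^2}R\le\gamma\log\Big(1+\frac{|v|}{12\gamma}\Big)+\frac1{12},\qquad\frac{|v|}{12\gamma}\le\frac{v^2}{8k}+\frac1{24\gamma}.
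\]
As $\gamma\le k/2$, we conclude that
\[
|\Lambda-1|\le\vartheta(\gamma v):=\frac{e^{1/8}}{720}(v^2+4)\Big(1+\frac{v^2}{8k}\Big)^{k/2}.
\]
On the other hand, for $|\eta|\le2\gamma$,
\[
|\hat a(\gamma v+i\eta)|\le\Big(1+\frac{v^2-4}{8k}\Big)^{-k}\le2\Big(1+\frac{v^2}{8k}\Big)^{-k}.
\]
Since $k\ge8$, it follows that
\begin{equation}\label{h2}
\|\hat a(\cdot+i\eta)\vartheta\|_{L^1}\le\frac{e^{1/8}\gamma}{360}\int_\R\frac{v^2+4}{(1+v^2/64)^4}\,dv=\frac{e^{1/8}\gamma}{360}\cdot42\pi .
\end{equation}

\emph{Step 3: conclusion.} Let $Z=\sqrt{G_s}(D)z$. By \eqref{PF},
\[
\cP_{F_s}=\int h_\Phi|Z|^2dy+\int H(y_0)\,B(a(\cdot-y_0),\Lambda-1)[Z]\,dy_0 .
\]
Apply Lemma \ref{loc} to $Z$, with $b=\gamma$ and $\alpha=0$, and note that
\[
\int H(y_0)e^{-2\gamma|y-y_0|}dy_0\le\frac2\gamma H(y).
\]
With \eqref{h1} and \eqref{h2} we obtain
\[
\cP_{F_s}\ge\Big(e^{-1/2}-\frac7{15}e^{1/8}\Big)\int H|Z|^2dy\ge0,
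\]
because $e^{-1/2}>0.60$ and $\frac7{15}e^{1/8}<0.53$.
\end{proof}

\subsection{The potential term near the energy-critical exponent}

We turn to cases (I) and (II). Write $s=1+\delta$, so that $\gamma=4+2\delta$ and $0\le\delta\le1/16$. In this subsection all constants depend on $n$ only. We use the splitting
\begin{equation}\label{split}
F_s=-p\omega+\omega^2+(F_s-F_1).
\end{equation}
The first term gives a coercive contribution, measured by
\[
\cD=\int h_\Phi|z|^2dy+\iint_{|y-y'|\le1}\frac{|\Phi(y)-\Phi(y')|}{|y-y'|^3}|z(y)-z(y')|^2dy\,dy' .
\]
The proof combines a ground state representation, in the spirit of \cite{FLS}, with the fact that $\Phi$ is generated by $z$ itself.

\begin{proposition}\label{coer}
In cases {\rm(I)} and {\rm(II)} we have $\cP_{-p\omega}\gtrsim\cD$.
\end{proposition}

\begin{proof}
Let $K_\tau$ be the heat kernel on $\R$, with $\hat K_\tau=e^{-\tau p^2}$. Since $\Phi$ is nonincreasing,
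\[
J_\tau(y,y')=(\Phi(y)-\Phi(y'))K_\tau'(y-y')\ge0,\qquad\int J_\tau\,dy'=K_\tau*h_\Phi .
\]
We have $\cP_{-p}=\int h_\Phi|z|^2$ and
\[
\cP_{pe^{-\tau p^2}}=-\iint J_\tau\re\big(z(y)\overline{z(y')}\big)=\frac12\iint J_\tau|z(y)-z(y')|^2-\int|z|^2K_\tau*h_\Phi .
\]
Now $\omega=\nu+\int_0^\infty(1-e^{-\tau p^2})\,d\varpi(\tau)$ with $d\varpi=(4\pi)^{-1/2}\tau^{-3/2}e^{-\nu^2\tau}d\tau$. Therefore
\[
\cP_{-p\omega}=\frac12\iint\Big(\int J_\tau\,d\varpi\Big)|z(y)-z(y')|^2+\int|z|^2\,\omega(D)h_\Phi .
\]
Since $\int|K_\tau'(y)|\,d\varpi\gtrsim|y|^{-3}$ for $|y|\le1$, it remains to prove
\begin{equation}\label{c1}
\int|z|^2\,\omega(D)h_\Phi\gtrsim\int|z|^2h_\Phi .
\end{equation}

Put $\rho=e^y|w|^2$. Then $|z|^2=e^y\rho$ and $e^yh_\Phi=(e^yh)*\rho$. So the two sides of \eqref{c1} are
\[
\frac1{2\pi}\int\re\big[\omega(\xi+i)\cH(1-i\xi)\big]|\hat\rho|^2d\xi\qquad\text{and}\qquad\frac1{2\pi}\int\re\cH(1-i\xi)\,|\hat\rho|^2d\xi .
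\]
By symmetry it suffices to consider $\xi\ge0$. Let $\psi=\Gamma'/\Gamma$. From \eqref{lap},
\[
\arg\cH(1-i\xi)=-\arctan\frac\xi{n-3}+\int_0^\delta\im\Big[\psi\Big(\frac32+t+\frac{i\xi}2\Big)-\psi\Big(\kappa+\frac12+t+\frac{i\xi}2\Big)\Big]dt .
\]
For $\alpha\ge1$ and $\eta\ge0$, the quantity $\im\psi(\alpha+i\eta)=\sum_{j\ge0}\eta/((\alpha+j)^2+\eta^2)$ lies in $[0,\pi/2]$ and is nonincreasing in $\alpha$. As $\kappa\ge1$, the last integral lies in $[0,\pi\delta/2]$. Also $0\le\arg\omega(\xi+i)\le\pi/4$. Hence
\[
-\arctan\frac\xi{n-3}\le\arg\big[\omega(\xi+i)\cH(1-i\xi)\big]\le\frac\pi4+\frac\pi{32}.
\]
The cosine of this argument is $\gtrsim\jb\xi^{-1}$, while $|\omega(\xi+i)|\sim\jb\xi$. Thus $\re[\omega(\xi+i)\cH(1-i\xi)]\gtrsim|\cH(1-i\xi)|$, and \eqref{c1} follows.
\end{proof}

For the rest of this subsection we are in case (II). We show that the other two terms of \eqref{split} cost only $O(\delta)\cD$, up to a time derivative. Put
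\[
h_0(y)=\min(e^{2y},e^{-\gamma y}),\qquad[a]_y=\|a\|_{H^{4/3}(y-1,y+1)} .
\]
Then
\begin{equation}\label{reg}
h\sim h_0,\qquad[h]_y\lesssim h_0(y).
\end{equation}
Indeed, $n-\gamma-1\ge15/8$, so Lemma \ref{ker} shows that $h\in H^{4/3}(\R)$ and that $h$ is continuous and positive. This gives \eqref{reg} on compact sets. As a function of $r=e^y<1$, $g$ is even and analytic, with $g=1-\frac{\gamma(n-2-\gamma)}{2n}r^2+\cdots$. This and $g(y)=e^{-\gamma y}g(-y)$ give \eqref{reg} for large $|y|$. Convolving with $|w|^2$, we get
\begin{equation}\label{reg2}
[h_\Phi]_y\lesssim h_\Phi(y),\qquad h_\Phi(y)\lesssim e^{\gamma|y-y'|}h_\Phi(y').
\end{equation}

\begin{lemma}\label{err}
Suppose that $[a]_y\lesssim h_\Phi(y)$ for all $y$. Let $\Theta$ be holomorphic near $\{|\im p|,|\im q|\le9/4\}$, with $|\Theta|\lesssim\jb p^{1/2}\jb q^{1/2}\jb{p-q}^{3/4}$ there. Then $|B(a,\Theta)[z]|\lesssim\cD$.
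\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$, and write $a=\int a\,\chi(\cdot-y_0)\,dy_0$. Apply Lemma \ref{loc} to each piece, with $b=9/4$ and $\alpha=1/2$. Since $4/3>3/4+1/2$, this gives
\[
|B(a,\Theta)[z]|\lesssim\int h_\Phi(y_0)\|W_{y_0}\|_{H^{1/2}}^2dy_0 .
\]
By the difference characterization of $H^{1/2}$,
\[
\|W_{y_0}\|_{H^{1/2}}^2\lesssim\int e^{-2b|y-y_0|}\Big(|z(y)|^2+\int_{|y-y'|\le1}\frac{|z(y)-z(y')|^2}{|y-y'|^2}dy'\Big)dy .
\]
Finally, \eqref{reg2} and $2b=9/2>33/8\ge\gamma$ imply $\int h_\Phi(y_0)e^{-2b|y-y_0|}dy_0\lesssim h_\Phi(y)$. They also imply $h_\Phi(y)\lesssim|\Phi(y)-\Phi(y')|/|y-y'|$ for $|y-y'|\le1$.
\end{proof}

\begin{lemma}\label{gard}
We have $\cP_{F_s-F_1}\ge-C\delta\cD$.
\end{lemma}

\begin{proof}
Let $G=(G_s-G_1)/\delta$. Since $G_\sigma=\sigma F_1^{\sigma-1}G_1$ and $F_1\ge1$, we have $G\ge0$ on $\R$. As $G$ is the mean of $\partial_\sigma G_\sigma$ over $[1,s]\subset[1,17/16]$,
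\[
|G|\lesssim\jb p^{5/4},\qquad|G'|\lesssim\jb p^{1/4}\qquad\text{for }|\im p|\le7/3 .
\]
Here we used $7/3<5/2\le\nu$. Hence $\re(G+C_0\omega)\ge\jb p$ in this strip if $C_0=C_0(n)$ is large. The function $\beta=(G+C_0\omega)^{1/2}$ is then holomorphic there and real on $\R$, with $|\beta|\lesssim\jb p^{5/8}$ and $|\beta'|\lesssim\jb p^{-1/4}$. Put
\[
\bar G(p,q)=\int_0^1G(q+t(p-q))\,dt,\qquad\Theta=\bar G(p,q)-\beta(p)\beta(q).
\]
Then
\[
\delta^{-1}\cP_{F_s-F_1}=\int h_\Phi|\beta(D)z|^2+B(h_\Phi,\Theta)[z].
\]
The first term is nonnegative, so it suffices to check that $\Theta$ satisfies the bound in Lemma \ref{err}. Let $M=\max(\jb p,\jb q)$. If $\jb{p-q}\ge M/4$, the trivial bound $|\Theta|\lesssim M^{5/4}$ is enough. Otherwise $\jb p\sim\jb q\sim M$, and
\[
|\Theta|\le|\bar G-G(p)|+C_0|\omega(p)|+|\beta(p)||\beta(p)-\beta(q)|\lesssim M+M^{3/8}\jb{p-q}\lesssim M\jb{p-q}^{3/8}.\qedhere
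\]
\end{proof}

The term $\omega^2$ in \eqref{split} is compensated by a weighted potential energy.

\begin{lemma}\label{quart}
There is a functional $\cQ(u)$ with $0\le\cQ\lesssim\|z\|_2^4$ and $|\cP_{\omega^2}-\frac d{dt}\cQ|\lesssim\delta\cD$.
\end{lemma}

\begin{proof}
Choose a smooth function $0\le\theta\le1$ with $\theta=1$ on $(-\infty,-1]$ and $\theta(y)+\theta(-y)=1$. Define
\[
g_1(y)=\int_y^\infty e^{-2\delta t}h(t)\,dt,\qquad\tilde g(y)=\theta(y)g_1(y)+(1-\theta(y))e^{-4sy}g_1(-y).
\]
Since $4s=\gamma+2\delta$, we have $0\le\tilde g\lesssim\min(1,e^{-4sy})$. Also $\tilde g(y)=e^{-4sy}\tilde g(-y)$. Let $\varrho=e^{2sy}|z|^2$ be the mass density in the variable $y$, and set
\[
\cQ=\frac12\iint e^{-4sy'}\tilde g(y-y')\varrho(y)\varrho(y')\,dy\,dy' .
\]
The kernel is symmetric and $\lesssim e^{-2s(y+y')}$, so $0\le\cQ\lesssim\|z\|_2^4$. Local mass conservation reads $\varrho_t=-2\partial_y(e^{2\delta y}\im(\bar zz_y))$. With $\tilde h=-e^{2\delta y}\tilde g'$, it gives
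\[
\frac{d\cQ}{dt}=-2\int(\tilde h*|w|^2)\im(\bar zz_y)\,dy .
\]
Since $\Theta_{\omega^2}=-(p+q)$, we obtain
\[
\cP_{\omega^2}-\frac{d\cQ}{dt}=B\big((\tilde h-h)*|w|^2,\ p+q\big)[z].
\]
By Lemma \ref{err} and \eqref{reg}, it is enough to show that $[\tilde h-h]_y\lesssim\delta h_0(y)$.

We have
\[
\tilde h-h=-e^{2\delta y}\big((1-\theta)e^{-4sy}d\big)',\qquad d(y)=g_1(-y)-e^{4sy}g_1(y),
\]
and this vanishes for $y\le-1$. So it suffices to prove $[d]_y+[d']_y\lesssim\delta$ for $y\ge-2$. The identity $g(-y)=e^{\gamma y}g(y)$ gives $d=d_1-d_2$, where
\[
d_1=\int_{-y}^\infty(e^{-2\delta t}-1)h(t)\,dt,\qquad d_2=\int_0^\infty(e^{-2\delta t}-1)e^{\gamma y}h(y+t)\,dt .
\]
The derivatives are
\[
d_1'=(e^{2\delta y}-1)h(-y),\qquad d_2'=\gamma d_2+2\delta\int_0^\infty e^{-2\delta t}e^{\gamma y}h(y+t)\,dt .
\]
The required bounds now follow from \eqref{reg}, Minkowski's inequality and $|e^{2\delta t}-1|\lesssim\delta e^{|t|}$.
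\end{proof}

By \eqref{split}, Proposition \ref{coer} and the last two lemmas,
\[
\cP_{F_s}-\frac{d\cQ}{dt}\ge(c-C\delta)\cD,
\]
with $c,C>0$ depending only on $n$. We fix $\varepsilon_n=\min(1/8,c/C)$, so that the right side is nonnegative in case (II).

\subsection{A Morawetz inequality}

Let $\cQ=\frac12\int\Phi|u|^2dx$ in case (I), let $\cQ$ be as in Lemma \ref{quart} in case (II), and let $\cQ=0$ in case (III). Define
\[
\cL(t)=(F_s(D)z,z)+\cQ .
\]

\begin{proposition}[Morawetz estimate]\label{mor}
We have $\|z\|_2^2\lesssim\cL\lesssim\|u\|_{\dot H^s}^2+\|u\|_{\dot H^s}^4$, without the quartic term in case {\rm(III)}, and
\[
\frac{d\cL}{dt}\le-c\|w\|_2^2=-c\big\|V*|u|^2\big\|_{L^\infty_x}.
\]
In case {\rm(I)} we also have $\cL\le4E$ and $\frac d{dt}\cL\le-c\|w\|_2^2-c\int h_\Phi|z|^2$.
\end{proposition}

\begin{proof}
In case (I), the bound $g\le\min(1,e^{-4y})$ gives
\begin{equation}\label{Qone}
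\cQ\le\frac12\iint e^{-2|y-y'|}|z(y)|^2|z(y')|^2dy\,dy' .
\end{equation}
So $0\le\cQ\lesssim\|z\|_2^4$ in all cases, and the bounds on $\cL$ follow from $1\le F_s\lesssim m$ and \eqref{mellin}.

In cases (II) and (III), the monotonicity follows from Lemmas \ref{ident} and \ref{kin}, combined with the choice of $\varepsilon_n$ and with Proposition \ref{high} respectively. In case (I) we have $\cL=2E-(D\omega(D)z,z)\le4E$, and $E$ is conserved. Moreover $\cK_{\omega^2}=0$, so $\cK_{-p\omega}=\cK_{F_1}$. It remains to apply Lemma \ref{ident} to $F=-p\omega$, together with Lemma \ref{kin} and Proposition \ref{coer}.
\end{proof}

\begin{remark}\label{barrier}
Let $F$ be nonconstant, positive on $\R$, and holomorphic and polynomially bounded near $|\im p|\le\gamma/2$. Suppose that $\cK_F\ge0$, and that $\cP_F\ge0$ for all $z\in C_c^\infty(\R)$ when $\Phi=|x|^{-\gamma}$ is the potential of a point mass. The second condition says that $\im F(p+i\gamma/2)\le0$. By the Phragm\'en--Lindel\"of principle, $-\pi<\arg F<0$ for $0<\im p<\gamma/2$, and then $\arg F(p+i)\ge-2\pi/\gamma$. At $p=-\sqrt{\nu^2-s^2}$ we have $\arg Q=\arcsin(s/\nu)$. So $\cK_F\ge0$ forces $s/\nu\le2\pi/\gamma$, that is,
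\[
\gamma(\gamma-2)\le2\pi(n-2).
\]
This is a limitation of the method and does not imply blow-up for larger $\gamma$.
\end{remark}

\section{Local theory}

It is enough to construct solutions with Schwartz data.

\begin{proposition}[Local existence and blow-up criterion]\label{lwp}
For a Schwartz function $\varphi$, the problem \eqref{eq} has a unique maximal solution $u\in C^1((T_-,T_+);\mathcal S(\R^n))$. It is radial if $\varphi$ is. For $\sigma\ge0$ and $0\le t<T_+$,
\begin{equation}\label{pers}
\|u(t)\|_{\dot H^\sigma}\le\|\varphi\|_{\dot H^\sigma}\exp\Big(C_\sigma\int_0^t\|u\|_Y^2\,d\tau\Big).
\end{equation}
If $T_+<\infty$, then $\|u\|_{L^2([0,T_+);Y)}=\infty$.
\end{proposition}

\begin{proof}
Fix $k>n/2$, so that $H^k\subset L^2\cap L^\infty\subset Y$. By Lemma \ref{tri}, $f$ is Lipschitz on bounded subsets of $H^k$. The contraction principle gives a unique maximal $H^k$ solution, whose norm is unbounded if $T_+<\infty$. Uniqueness implies that radial symmetry is preserved. Lemma \ref{tri} and Gronwall's inequality give persistence of every $H^\sigma$ norm and the bound \eqref{pers}, and hence the blow-up criterion.

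The real potential $\Phi$ and all its spatial derivatives are therefore bounded on compact time intervals. Commuting $x^\alpha$ with $i\partial_t+\Delta-\Phi$ produces only terms with fewer powers of $x$. The usual induction on $|\alpha|$, with truncated weights, then shows that $x^\alpha u$ is continuous in every $H^\sigma$.
\end{proof}

\section{Perturbation result}

\begin{lemma}[Perturbation lemma]\label{pert}
Let $u,v\in C^0_t(I;\dot H^s)$ solve the equation in \eqref{eq} on an interval $I\ni0$. Suppose that their norms in $L^\infty_t\dot H^s\cap L^2_tY$ are at most $M$. Then
\[
\|u-v\|_{\dot S^s(I)}+\|u-v\|_{L^2_t(I;Y)}\le C(M)\|u(0)-v(0)\|_{\dot H^s}.
\]
\end{lemma}

\begin{proof}
Divide $I$ into $O(1+M^2/\eta^2)$ intervals on which the $L^2_tY$ norms of $u$ and $v$ are at most $\eta$. On each of them, Lemma \ref{tri} gives
\[
\|f(u)-f(v)\|_{L^1_t\dot H^s}\lesssim\eta^2\|u-v\|_{L^\infty_t\dot H^s}+\eta M\|u-v\|_{L^2_tY}.
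\]
For $\eta=\eta(M)$ small, these terms are absorbed by the left side of Lemma \ref{str}. Iterating over the intervals proves the claim.
\end{proof}

\section{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\varphi\neq0$ is a radial Schwartz function. Put $\mathcal A=A^2+A^4$, or $\mathcal A=A^2$ in case (III). By Proposition \ref{mor},
\begin{equation}\label{ap}
\sup_{0\le t<T_+}\|z(t)\|_2^2+\int_0^{T_+}\|u\|_Y^2\,dt\lesssim\mathcal A .
\end{equation}
Hence $T_+=\infty$ by Proposition \ref{lwp}. The symmetry $u(t)\mapsto\bar u(-t)$ gives the same for negative times. This proves \eqref{b1}.

Next we bound $N(t)=\|u(t)\|_{\dot H^s}$. In case (I), conservation of energy gives $N\lesssim A+A^2$. In the other cases we use \eqref{mellin}. The free flow preserves $N$, so
\[
\frac d{dt}N^2=-\cP_m=-B(h_\Phi,\Theta_m)[z].
\]
Here $|\hat h_\Phi|\le|\hat h|\,\|w\|_2^2$ and
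\[
|\Theta_m|\lesssim\max(\jb p,\jb q)^{2s-1}\lesssim\big(\jb p\jb q\jb{p-q}\big)^{s-1/2}.
\]
In cases (II) and (III) we have $n-\gamma-1>s+1/2$, so $\jb\xi^{s-1/2}\hat h\in L^1$. By \eqref{schur} and interpolation,
\[
\Big|\frac d{dt}N^2\Big|\lesssim\|w\|_2^2\|z\|_{H^{s-1/2}}^2\lesssim\|w\|_2^2\|z\|_2^{1/s}N^{2-1/s}.
\]
Integrating the resulting inequality for $N^{1/s}$ and using \eqref{ap}, we get $N\lesssim A+\mathcal A^{s+1/2}$. Thus $\sup_tN\lesssim A(1+A)^{4s+1}$ in all cases. Lemma \ref{tri} now gives
\begin{equation}\label{fu}
\|f(u)\|_{L^1_t(\R;\dot H^s)}\lesssim\mathcal A\sup_tN\lesssim A(1+A)^{2\gamma+1},
\end{equation}
and \eqref{b2} follows from Lemma \ref{str}.

For a general radial $\varphi\in\dot H^s$, take radial Schwartz data converging to $\varphi$ in $\dot H^s$. By the bounds just proved and Lemma \ref{pert}, the solutions form a Cauchy sequence in $\dot S^s(\R)\cap L^2_tY$. By Lemma \ref{tri}, the limit solves \eqref{eq} and obeys \eqref{b1}, \eqref{b2} and \eqref{fu}. Uniqueness follows from Lemma \ref{pert} on compact intervals.
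\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{fu}, $e^{-it\Delta}u(t)$ converges in $\dot H^s$ as $t\to\pm\infty$. The Lipschitz dependence is Lemma \ref{pert}. The $H^\sigma$ bound follows from \eqref{pers} and \eqref{b1} by approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By approximation and Fatou's lemma we may assume that $\varphi$ is a Schwartz function. Proposition \ref{mor} and time reversal give
\[
\int_\R\Big(\|w\|_2^2+\int h_\Phi|z|^2dy\Big)dt\lesssim E .
\]
Lemma \ref{ident} with $F(p)=p$ reads
\[
\frac d{dt}(Dz,z)=-2\|w_y\|_2^2+2(\nu^2-1)\|w\|_2^2+\int h_\Phi|z|^2dy .
\]
Since $|(Dz,z)|\lesssim\|z\|_{H^1}^2\lesssim E$, we also get $\int_\R\|w_y\|_2^2\,dt\lesssim E$. As $\||x|^{-1}\nabla u\|_2=\|w_y-(\nu-1)w\|_2$, this proves \eqref{b3}.

Let $r=6n/(3n-8)$. By H\"older's inequality and the Sobolev embedding on the line,
\[
\|u\|_{L^r(\R^n)}\sim\big\||w|^{1/3}|z|^{2/3}\big\|_{L^r(\R)}\le\|w\|_2^{1/3}\|z\|_{2n/(n-4)}^{2/3}\lesssim\|w\|_2^{1/3}E^{1/3}.
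\]
Taking the sixth power and integrating in time gives \eqref{b4}.

It remains to prove optimality. Lemma \ref{ident} with $F=1$ gives $\frac d{dt}\|z\|_2^2=-4(Dw,w)$. Since $\|z\|_2^2\le\|w\|_2\|u\|_2$ and the mass is conserved, $\|z(t)\|_2\to0$ along a sequence of times tending to $+\infty$. Therefore
\[
\|z(0)\|_2^2\le4\|w\|_{L^2_{t,y}}\|w_y\|_{L^2_{t,y}}\lesssim E^{1/2}\|w\|_{L^2_{t,y}}.
\]
Fix $0\ne\chi\in C_c^\infty(\R)$ and choose the data so that $z(0,y)=\alpha\chi(y/L)$, where $0<\alpha\le1\le L$. By \eqref{mellin} and \eqref{Qone}, $E\sim\alpha^2L\sim\|z(0)\|_2^2$. By continuity in $\alpha$ and $L$, every $E>0$ occurs. For these solutions
\[
\int_\R\big\|V*|u|^2\big\|_{L^\infty_x}dt=\|w\|_{L^2_{t,y}}^2\gtrsim E .\qedhere
\]
\end{proof}

\end{document}
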